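\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tp}{\mathrm{top}}

\title{The cycle map on the Chow cohomology of complete varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

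\begin{abstract}
We determine when there is a natural map from Fulton--MacPherson Chow
cohomology to singular cohomology. On complete complex varieties such a map
exists if and only if the coefficient ring contains $\QQ$, and it can then be
chosen to respect products, cap products and Chern classes. With rational
coefficients, every such map gives rise to a non-measurable function. No such
map exists for the bivariant groups of projective schemes, or for
quasi-projective varieties with terminal singularities. We also treat
operational $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

The Chow groups of any complex variety map to its Borel--Moore homology, and
the Chow ring of a smooth variety maps to its cohomology ring. For singular
varieties, Fulton and MacPherson \cite{FuMa:81} introduced the operational ring
$A^*_{\op}(X)$ as a substitute for the Chow ring. One of the basic problems
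about this ring is whether it has a natural map to $H^{2*}(X)$. For complete
$X$, work of Bloch, Gillet and Soul\'e \cite{BGS:95} gives a natural map to the
top weight quotient $\Gr^W_{2p}H^{2p}(X,\QQ)$. In the other direction, Totaro
\cite{Tot:14} proved that there is no functorial map
$A^1_{\op}(X)\to H^2(X,\QQ)$ which extends the usual one on smooth varieties
\emph{and is well behaved in families}, even for normal projective varieties.
His theorem does not decide whether a functorial map exists on complete
varieties.

Our main result, Theorem \ref{thm.main}, says that it does. There is a natural
ring homomorphism $A^*_{\op}(X)\to H^{2*}(X,\QQ)$ on all complete complex
schemes, compatible with cap products and Chern classes. In particular, the
hypothesis on families cannot be removed from Totaro's theorem for projective
varieties. There is an $\ell$-adic version in every characteristic (Theorem
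\ref{thm.ladic}) and a version for the operational $K$-theory of Anderson and
Payne (Theorem \ref{thm.K}).

The construction depends on one choice, a $\QQ$-linear retraction
$\CC\to\QQ$. This is unavoidable. Theorem \ref{thm.measure} shows that any
natural map, even one defined only in degree one and only on normal projective
rational surfaces, produces such a retraction. Thus no natural map varies
measurably in families, and the existence of one cannot be proved from the
axiom of dependent choice alone.

The remaining forms of the problem have negative answers, with no hypothesis
on families. If some prime is not invertible in the coefficient ring, or if
quasi-projective varieties are allowed, then there are operational classes
which correspond to no cohomology class at all. The point of Theorem
\ref{thm.norep} is that this already happens on locally factorial varieties
with terminal hypersurface singularities. Finally, Theorem \ref{thm.bivariant}
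shows that there is no transformation of bivariant theories, even rationally
and on projective schemes.

\subsection{Outline of the proof}
To prove Theorem \ref{thm.main} we lift the map of Bloch, Gillet and Soul\'e
through a natural, multiplicative splitting of the weight filtration. Deligne
constructed such a splitting over $\CC$. It is known that splittings also exist
over $\QQ$; see Morgan \cite{Mor:78} and, for a functorial statement, Cirici
and Horel \cite{CiHo:20}. We give a short proof which makes the choice
explicit: a multiplicative grading is the same thing as a derivation, and the
conditions on that derivation are linear.

The negative results all use Kimura's exact sequence \cite{Kim:92} to produce
or to kill operational classes. For Theorem \ref{thm.measure} we contract a
triangle of rational curves on a rational surface. Lifting an operational class
to cohomology then amounts to choosing a logarithm, and functoriality forces
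the logarithm to be a homomorphism. The idea of using a varying extension class
as an obstruction is Totaro's. Our surfaces are variants of an example of Bloch
\cite[Appendix A]{Jan:90}, and the numbers whose logarithms appear are periods
in the sense of Looijenga \cite{Loo:81}. For Theorem \ref{thm.norep} we first
build reducible examples and then use the Cayley trick to improve their
singularities.

\section{Background on Chow Cohomology and Weights}

Schemes are separated and of finite type over $\CC$, except in Section
\ref{sec.ladic}. Varieties are reduced and irreducible. The letter $\Lambda$
denotes a nonzero commutative ring, and we suppress Tate twists.

\subsection{Chow Cohomology and Kimura's Exact Sequence}
We use the bivariant Chow groups $A^p(X\to Y)$ of \cite[Chapter 17]{Ful:84}.
The \textbf{Chow cohomology} of $X$ is
$A^*_{\op}(X)=A^*(X\xrightarrow{\mathrm{id}}X)$. If $Y$ is smooth of dimension
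$n$, then evaluation on $[Y]$ identifies $A^p(X\to Y)$ with $A_{n-p}(X)$
\cite[Propositions 17.3.1 and 17.4.2]{Ful:84}. In particular $A^*_{\op}(Y)$ is
the Chow ring, and it has the usual cycle map $\cl$ to $H^{2*}(Y,\Lambda)$.

A proper morphism $X'\to X$ is an \textbf{envelope} if each subvariety of $X$
is the birational image of a subvariety of $X'$.

\begin{prop}[{\cite[Lemma 2.1, Theorems 2.3 and 3.1]{Kim:92}}]\label{prop.kimura}
Pullback along an envelope $\pi\colon X'\to X$ is injective on $A^*(Z\to X)$
for every $Z\to X$. If $\pi$ is an isomorphism over the complement of a closed
subscheme $S$, and $E=\pi^{-1}(S)$, then the sequence
\[
0\to A^p_{\op}(X)\to A^p_{\op}(X')\oplus A^p_{\op}(S)\to A^p_{\op}(E)
\]
is exact.
\end{prop}

Consequently, a line bundle which is trivial on each irreducible component of a
reduced scheme has zero operational Chern class. Its topological Chern class
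need not vanish. We will use two examples of this.

\begin{exa}\label{ex.moore}
Let $\ell$ be a prime, and let $K$ triangulate the space obtained by attaching
a disc to a circle by a map of degree $\ell$. Let $D\subset\PP^N$ be the union
of the coordinate subspaces indexed by the simplices of $K$. The map
\[
\mu\colon D\to|K|,\qquad [z_i]\mapsto\Bigl(|z_i|^2\big/\textstyle\sum_j|z_j|^2\Bigr)
\]
has a continuous section, given by square roots, so $\mu^*$ is injective on
cohomology.

The flat line bundle on $|K|$ with monodromy $e^{2\pi i/\ell}$ has a first
Chern class which generates $H^2(|K|,\Lambda)=\Lambda/\ell\Lambda$. By GAGA its
pullback to $D$ is an algebraic line bundle $M$. The components of $D$ are
simply connected, so $M$ is trivial on each of them. For large $n$, the bundles
$M(n)$ and $\OO_D(n)$ embed $D$ in a product $Y$ of two projective spaces. The
class $c=c_1(\OO(1,-1))\in A^1_{\op}(Y)$ then satisfies
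\begin{equation}\label{eq.kernel}
c|_D=0\ \text{ in }A^1_{\op}(D),\qquad \cl(c)|_D\neq0\ \text{ in }H^2(D,\Lambda)
\end{equation}
whenever $\ell$ is not invertible in $\Lambda$.
\end{exa}

\begin{exa}\label{ex.rulings}
On $Q=\PP^1\times\PP^1$ let $L=\OO(1,1)$, $h=c_1(L)$ and $c=c_1(\OO(1,0))$. Let
$R=R_1\cup R_2$, where $R_1=\PP^1\times\{0\}$ and $R_2=\{0\}\times\PP^1$. Then
$c=h$ on $R_1$ and $c=0$ on $R_2$. In $H^2(R,\Lambda)=\Lambda^2$ we have
$c=(1,0)$ and $h=(1,1)$, so $c$ is not a multiple of $h$.

Let $Y$ be the complement of the zero section in $L$, and let $D\subset Y$ be
the preimage of $R$. The pullback of $c$ vanishes on both components of $D$. By
the Gysin sequence, the kernel of $H^2(R,\Lambda)\to H^2(D,\Lambda)$ is
$\Lambda h$. Hence \eqref{eq.kernel} holds for every $\Lambda$.
\end{exa}

\subsection{Cycle Maps}

\begin{defn}
A \textbf{cycle map} with coefficients in $\Lambda$ on a full subcategory of
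schemes is a collection of additive maps
$\cl\colon A^p_{\op}(X)\to H^{2p}(X,\Lambda)$ which commute with pullback and
agree with the usual maps when $X$ is smooth.

A class $u\in H^{2p}(X,\Lambda)$ \textbf{represents} $c\in A^p_{\op}(X)$ if
$f^*u=\cl(f^*c)$ for every morphism $f\colon T\to X$ from a smooth
quasi-projective variety.
\end{defn}

If $X$ is complete it is enough to test projective $T$, because $f$ extends to
some smooth projective compactification of $T$. Thus a cycle map on a category
of complete schemes which contains the smooth projective varieties sends each
class to a representative of it.

\subsection{The Weight Filtration}
Every complete scheme $X$ has a proper hypercovering $X_\bullet\to X$ by smooth
projective schemes. The spectral sequence
$H^b(X_a,\QQ)\Rightarrow H^{a+b}(X,\QQ)$ defines the weight filtration $W$, and
it degenerates at $E_2$ \cite[Sections 8.1 and 8.2]{Del:74}. In particular
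$W_kH^k(X,\QQ)=H^k(X,\QQ)$, and there is an exact sequence
\begin{equation}\label{eq.top}
0\to\Gr^W_kH^k(X,\QQ)\to H^k(X_0,\QQ)\xrightarrow{d_0^*-d_1^*}H^k(X_1,\QQ).
\end{equation}
Pullbacks and cup products are morphisms of mixed Hodge structures.

Every mixed Hodge structure $H$ has a \textbf{Deligne splitting}
$H_\CC=\bigoplus I^{a,b}$, with $W_jH_\CC=\bigoplus_{a+b\le j}I^{a,b}$. It is
functorial and compatible with tensor products \cite[Theorem 2.13]{CKS:86}.

\section{The Cycle Map of a Complete Variety}

\begin{thm}\label{thm.main}
Each $\QQ$-linear map $\rho\colon\CC\to\QQ$ with $\rho(1)=1$ determines a cycle
map
\[
\cl_\rho\colon A^*_{\op}(X)\to H^{2*}(X,\QQ)
\]
on the category of complete schemes. It has the following properties.
\begin{enumerate}
\item It is a ring homomorphism.
\item For every morphism $g\colon X'\to X$ and every $\alpha\in A_*(X')$, the
Borel--Moore class of $g^*c\cap\alpha$ is $g^*\cl_\rho(c)\cap\cl(\alpha)$.
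\item It sends the Chern classes of a vector bundle to its topological Chern
classes.
\end{enumerate}
\end{thm}

The proof occupies the next three subsections.

\subsection{Weight Operators}

\begin{defn}
A \textbf{weight operator} is a collection of degree-preserving linear
endomorphisms $\theta$ of $H^*(X,\QQ)$, one for each complete scheme $X$, such
that
\begin{equation}\label{eq.theta}
\theta f^*=f^*\theta,\qquad
\theta(uv)=\theta(u)v+u\theta(v),\qquad
(\theta-j)W_j\subset W_{j-1}
\end{equation}
for all morphisms $f$, classes $u,v$ and integers $j$.
\end{defn}

\begin{lem}\label{lem.theta}
Each $\rho$ as in Theorem \ref{thm.main} determines a weight operator
$\theta_\rho$. It acts as multiplication by $2p$ on the image of any morphism
of mixed Hodge structures $\QQ(-p)\to H^{2p}(X,\QQ)$.
\end{lem}

\begin{proof}
Let $\theta_\CC$ act on $I^{a,b}\subset H^*(X,\CC)$ as multiplication by $a+b$.
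It satisfies \eqref{eq.theta} by the properties of the Deligne splitting. The
map
\[
1\otimes\rho\colon H^*(X,\QQ)\otimes_\QQ\CC\to H^*(X,\QQ)
\]
commutes with pullbacks and with multiplication by rational classes. It also
preserves $W$ and fixes every rational class. Hence
$\theta_\rho(u)=(1\otimes\rho)(\theta_\CC u)$ satisfies \eqref{eq.theta}. The
image of $\QQ(-p)$ lies in $I^{p,p}$, which gives the last statement.
\end{proof}

\subsection{Extension from Smooth Varieties}
Given a weight operator, put
\[
V(X)=\bigoplus_k\ker\bigl(\theta-k\colon H^k(X,\QQ)\to H^k(X,\QQ)\bigr).
\]

\begin{prop}\label{prop.extend}
Let $F$ be a contravariant functor from complete schemes to rings, and let
$\varphi\colon F(T)\to H^*(T,\QQ)$ be a natural ring homomorphism defined for
smooth projective schemes $T$. Then $\varphi$ extends uniquely to a natural
ring homomorphism $F(X)\to V(X)$ on all complete schemes.
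\end{prop}

\begin{proof}
The first two conditions in \eqref{eq.theta} show that $V(X)$ is a subring and
that pullbacks preserve these subrings. By the third, $\theta$ is annihilated
on $H^k$ by $\prod_{j=0}^k(\theta-j)$. So $\theta$ is diagonalizable, and its
$j$-eigenspace maps isomorphically onto $\Gr^W_j$. Therefore $V(T)=H^*(T,\QQ)$
for smooth projective $T$. Moreover, \eqref{eq.top} identifies $V(X)$ with the
subring of $H^*(X_0,\QQ)$ on which $d_0^*=d_1^*$.

For $c\in F(X)$, the class $\varphi(c|_{X_0})$ lies in this subring. Let
$\varphi(c)\in V(X)$ be the corresponding element. This defines a ring
homomorphism, and it is the only possible definition.

Let $f\colon T\to X$ be a morphism with $T$ smooth and projective. Choose a
smooth projective scheme $T'$ which surjects onto $T\times_XX_0$. The classes
$f^*\varphi(c)$ and $\varphi(f^*c)$ both pull back to $\varphi(c|_{T'})$.
Pullback along a surjection of smooth projective schemes is injective, so
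\begin{equation}\label{eq.test}
f^*\varphi(c)=\varphi(f^*c).
\end{equation}
Now let $g\colon X'\to X$ be any morphism of complete schemes. By
\eqref{eq.test}, the elements $g^*\varphi(c)$ and $\varphi(g^*c)$ of $V(X')$
have the same pullback to $X'_0$. Hence they are equal.
\end{proof}

\subsection{Completion of the Proof}
Apply Proposition \ref{prop.extend} to $F=A^*_{\op}$, the usual cycle map and
the operator $\theta_\rho$. This gives a natural ring homomorphism $\cl_\rho$.
If $X$ is smooth and complete, its cohomology injects into that of $X_0$, so
$\cl_\rho$ is the usual map. This proves that $\cl_\rho$ is a cycle map
satisfying (1).

For (2), resolution of singularities and the projection formula reduce us to
the case where $X'$ is a smooth quasi-projective variety and $\alpha=[X']$. In
that case the assertion is that $\cl_\rho(c)$ represents $c$, which we know.

For (3), the topological Chern class $c_p^{\tp}(E)$ is the image of a generator
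under a morphism of mixed Hodge structures $\QQ(-p)\to H^{2p}(X,\QQ)$
\cite[Section 9.1]{Del:74}. By Lemma \ref{lem.theta} it lies in $V(X)$. It has
the same pullback to $X_0$ as $\cl_\rho(c_p(E))$, so the two classes agree.
\qed

\begin{rem}
Taking real parts in place of $\rho$ gives a canonical cycle map with real
coefficients.
\end{rem}

\subsection{Other Ground Fields}\label{sec.ladic}

\begin{thm}\label{thm.ladic}
Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$.
On complete $k$-schemes there is a natural ring homomorphism
$A^*_{\op}(X)\to H^{2*}_{\text{\rm \'et}}(X,\QQ_\ell)$ which is the usual cycle
map when $X$ is smooth and projective.
\end{thm}

\begin{proof}
Smooth projective hypercoverings exist by \cite{dJ:96}, and we define $W$ by
their spectral sequences. A finite diagram of complete schemes, together with
sufficiently long truncations of their hypercoverings, spreads out over a
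finitely generated subring of $k$. After shrinking the base, all the cohomology
sheaves are lisse. Specializing at a closed point, we obtain a diagram over a
finite field with the same cohomology rings, maps and filtrations.

By the Weil conjectures \cite{Del:74a}, the eigenvalues of Frobenius on
$\Gr^W_j$ have weight $j$. Hence $W$ does not depend on the hypercovering, and
\eqref{eq.top} holds. Let $\theta$ be multiplication by $j$ on the sum of the
generalized eigenspaces of weight $j$. This operator is defined over
$\QQ_\ell$, because the characteristic polynomials on the different $\Gr^W_j$
are coprime. It satisfies \eqref{eq.theta} on the given diagram.

Now regard \eqref{eq.theta} as a system of linear equations over $\QQ_\ell$ in
the matrix entries of all the operators, with $X$ running over a skeleton of
the category. Each equation involves finitely many unknowns, and we have shown
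that each finite subsystem has a solution. So the span of the equations, in the
space of affine-linear forms in the unknowns, does not contain the constant
$1$. A linear functional which kills this span and sends $1$ to $1$ solves the
whole system. Thus a weight operator exists, and the proof of Proposition
\ref{prop.extend} applies.
\end{proof}

\section{Rational Cycle Maps Are Not Measurable}

\begin{thm}\label{thm.measure}
Any cycle map $A^1_{\op}(X)\to H^2(X,\QQ)$ on the category of normal projective
rational surfaces determines a $\QQ$-linear map $\rho\colon\CC\to\QQ$ with
$\rho(1)=1$.
\end{thm}

\subsection{Surfaces with a Cusp}
Let $C\subset\PP^2$ be the triangle $xyz=0$. Call a finite set $\Sigma$ of
smooth points of $C$ \textbf{admissible} if it is the transverse intersection
of $C$ with a curve $G$ of some degree $e\geq4$.

Every finite set of smooth points lies in an admissible one. To see this, add
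points until each side has the same number $e\ge4$ of them, with at least two
new points on one side. The line bundles on $C$ of a given multidegree form a
torsor under $\CC^*$. So we can move these two points, keeping all the points
distinct, until the divisor belongs to $|\OO_C(e)|$. Finally, every section of
$\OO_C(e)$ extends to $\PP^2$.

Let $Y_\Sigma$ be the blowup of $\PP^2$ along an admissible set $\Sigma$, with
exceptional curves $E_a$ and hyperplane class $H$. We identify $C$ with its
strict transform. The class
\[
eH-\sum_{a\in\Sigma}E_a=C+(e-3)H
\]
is base point free, because the strict transform of $G$ belongs to it and
misses $C$. It has degree zero on the sides of $C$ and positive degree on every
other curve. It therefore defines a morphism $Y_\Sigma\to X_\Sigma$ onto a
normal projective surface, which contracts $C$ to a point and is an isomorphism
elsewhere. An inclusion $\Sigma\subset\Sigma'$ induces a morphism
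$X_{\Sigma'}\to X_\Sigma$.

As a topological space, $X_\Sigma=Y_\Sigma/C$. Since $H^1(Y_\Sigma,\QQ)=0$, we
have an exact sequence
\begin{equation}\label{eq.cusp}
0\to H^1(C,\QQ)\to H^2(X_\Sigma,\QQ)\to H^2(Y_\Sigma,\QQ),
\end{equation}
in which $H^1(C,\QQ)$ is one-dimensional.

\subsection{Operational and Topological Classes}
Use the coordinate $\zeta=x/y$ on the side $z=0$, so that the nodes on this
side are $0$ and $\infty$. Let $a\in\CC^*$ and $s\in\CC$, and suppose that both
$a$ and $b=ae^s$ lie in $\Sigma$. The divisor $E_b-E_a$ has degree zero on each
side of $C$. By Proposition \ref{prop.kimura}, it is the pullback of a unique
class
\[
c(a,s)\in A^1_{\op}(X_\Sigma).
\]

Choose a continuous real function $t$ on the union of the other two sides, with
value $1$ at the node $\zeta=0$ and value $0$ at the node $\zeta=\infty$.
Multiply the canonical rational section of $\OO(E_b-E_a)|_C$ by
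\[
\frac{\zeta-a}{\zeta-b}\ \text{ on the side }z=0,\qquad
e^{-st}\ \text{ on the other two sides.}
\]
These functions agree at the two nodes, so the result is a continuous
trivialization of $\OO(E_b-E_a)$ along $C$. It defines a topological line
bundle on $X_\Sigma$. Let
\[
u(a,s)\in H^2(X_\Sigma,\QQ)
\]
be its first Chern class. Any two choices of $t$ are joined by a linear
homotopy, so $u(a,s)$ does not depend on $t$. From the formulas we get
\begin{equation}\label{eq.additive}
c(a,s+s')=c(a,s)+c(ae^s,s'),\qquad u(a,s+s')=u(a,s)+u(ae^s,s'),
\end{equation}
provided that $\Sigma$ contains the three points involved.

For $s=2\pi i$ the line bundle on $Y_\Sigma$ is trivial, and the trivialization
is a map $C\to\CC^*$ which winds once around the origin. Therefore
$\eta=u(a,2\pi i)$ spans the image of $H^1(C,\QQ)$ in \eqref{eq.cusp}. It does
not depend on $a$.

\subsection{Completion of the Proof}
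Let $\cl$ be a cycle map. The classes $u(a,s)$ and $\cl(c(a,s))$ have the same
pullback to $Y_\Sigma$. By \eqref{eq.cusp}, there is a unique rational number
$\psi(s)$ with
\[
u(a,s)-\cl(c(a,s))=\psi(s)\,\eta.
\]

This number does not depend on $\Sigma$. Indeed, any two admissible sets lie in
a third, and all three classes are compatible with pullback along
$X_{\Sigma'}\to X_\Sigma$. It does not depend on $a$ either. The automorphism
$g(x:y:z)=(\lambda x:y:z)$ induces an isomorphism $X_\Sigma\to X_{g\Sigma}$,
which pulls back $c(\lambda a,s)$, $u(\lambda a,s)$ and $\eta$ to $c(a,s)$,
$u(a,s)$ and $\eta$.

By \eqref{eq.additive}, the function $\psi\colon\CC\to\QQ$ is additive, and
hence $\QQ$-linear. Since $c(a,2\pi i)=0$, we have $\psi(2\pi i)=1$. Put
$\rho(s)=\psi(2\pi is)$. \qed

\begin{rem}
The restriction of $\rho$ to $\RR$ is a discontinuous additive function. So it
is not Lebesgue measurable, and it does not have the Baire property. The proof
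above needs no more than the axiom of dependent choice (DC). Shelah
\cite{She:84} showed that if ZF is consistent, then so is ZF $+$ DC together
with the statement that every set of reals has the Baire property. Hence, if ZF
is consistent, the existence of a rational cycle map on projective varieties
cannot be proved in ZF $+$ DC.
\end{rem}

\section{Operational Classes without Representatives}

\begin{thm}\label{thm.norep}
\leavevmode
\begin{enumerate}
\item For every prime $\ell$ there are a projective variety $X$ and a class in
$A^*_{\op}(X)$ which has no representative with coefficients in any ring in
which $\ell$ is not invertible.
\item There are a quasi-projective variety $X$ and a class in $A^*_{\op}(X)$
which has no representative with coefficients in any nonzero ring.
\end{enumerate}
In both cases $X$ can be taken to be a locally factorial hypersurface in a
smooth variety, with terminal singularities.
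\end{thm}

Together with Theorem \ref{thm.main}, part (1) gives the following.

\begin{cor}
A cycle map with coefficients in $\Lambda$ exists on complete schemes if and
only if $\Lambda$ is a $\QQ$-algebra. The same is true on projective varieties
with locally factorial terminal singularities.
\end{cor}

\subsection{Reducible Examples}
Let $D\subset Y$ and $c\in A^1_{\op}(Y)$ be as in Example \ref{ex.moore} for
part (1), and as in Example \ref{ex.rulings} for part (2). Glue two copies of
$Y$ along $D$ to obtain
\[
X_0=\Spec_Y(\OO_Y\times_{\OO_D}\OO_Y).
\]
This scheme is finite over $Y$, so it is projective in the first case and
quasi-projective in the second.

Apply Proposition \ref{prop.kimura} to the envelope $Y\sqcup Y\to X_0$. Since
$c|_D=0$, there is a class $c_0\in A^1_{\op}(X_0)$ which restricts to $c$ on the
first copy of $Y$ and to $0$ on the second. A representative of $c_0$ would
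restrict on $D$ both to $\cl(c)|_D$ and to $0$. This contradicts
\eqref{eq.kernel}, so $c_0$ has no representative.

\subsection{The Cayley Trick}
Embed $X_0$ in a projective space with coordinates $x$, and let
$f_1,\dots,f_r$ be forms which define its closure. Add three new coordinates
$z_1,z_2,z_3$. Let $P$ be the resulting projective space, with the boundary
$\overline{X_0}\setminus X_0$ removed. Then $X_0\subset P$ is the zero scheme
of the section $s=(z_1,z_2,z_3,f_1,\dots,f_r)$ of a sum of line bundles $E$.
Write $k+1=r+3$ for the rank of $E$.

Let $q\colon B\to P$ be the bundle of hyperplanes in $E$, with tautological
sequence
\[
0\to N\to q^*E\to\OO_B(1)\to0.
\]
Define $X\subset B$ to be the zero scheme of the image of $q^*s$ in $\OO_B(1)$.
It is projective whenever $X_0$ is.

\begin{lem}
The scheme $X$ is a locally factorial variety with terminal singularities.
\end{lem}

\begin{proof}
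In homogeneous coordinates $(y,y')$ on the fibers of $q$, the equation of $X$
is
\[
y_1z_1+y_2z_2+y_3z_3+\sum_iy_i'f_i(x)=0.
\]
At a singular point all the $y_j$ and $z_j$ vanish. So some $x$-coordinate and
some $y'$-coordinate are nonzero. In the corresponding affine chart the
equation is $y_1z_1+y_2z_2+y_3z_3+g(w)=0$, where $w$ denotes the remaining
coordinates.

The singular locus therefore has codimension at least $5$ in $X$. Hence $X$ is
normal, and it is locally factorial by Grothendieck's theorem
\cite[XI, Corollaire 3.14]{SGA2}. The proper surjection $X\to P$ has connected
fibers, so $X$ is connected and thus irreducible.

The fibers of the flat map $w$ are smooth or have an ordinary double point of
dimension $5$, so they are terminal. A normal variety is terminal near any
Cartier divisor which is terminal \cite[Chapter VI, Section 5]{Nak:04}.
Applying this to one coordinate of $w$ at a time shows that $X$ is terminal.
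\end{proof}

\subsection{Completion of the Proof}
On $X$, the section $q^*s$ lies in the rank $k$ bundle $N$. Its zero scheme is
$Z=q^{-1}(X_0)$, which is a $\PP^k$-bundle over $X_0$. Let $j\colon Z\to X$ be
the inclusion, and let $\epsilon\in A^k(Z\to X)$ be the localized top Chern
class of this section \cite[Section 14.1]{Ful:84}. Put
\[
c=j_*(q^*c_0\cdot\epsilon)\in A^{k+1}_{\op}(X).
\]
The section vanishes identically on $Z$, so $c|_Z=q^*c_0\cdot c_k(N)$. On a
fiber of $q$ we have $N=\Omega^1_{\PP^k}(1)$, and so $c_k(N)$ has degree
$(-1)^k$ there.

Suppose that $u$ represents $c$. Integrating along the fibers of $Z\to X_0$, we
obtain a class
\[
v=(-1)^kq_*(u|_Z)\in H^2(X_0,\Lambda).
\]
Let $T\to X_0$ be a morphism from a smooth quasi-projective variety. Then
$Z\times_{X_0}T$ is also smooth and quasi-projective. Integration along the
fibers commutes with base change, so
\[
v|_T=(-1)^kq_*\cl\bigl(q^*(c_0|_T)\cdot c_k(N)\bigr)=\cl(c_0|_T).
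\]
Thus $v$ represents $c_0$, which is impossible. \qed

\section{The Bivariant Theory}

For a proper morphism $f\colon X\to Y$, the topological bivariant groups of
\cite{FuMa:81} are
\[
H^i(X\to Y,\Lambda)=\Hom(Rf_*\Lambda_X,\Lambda_Y[i]).
\]
A \textbf{Grothendieck transformation} between bivariant theories is a
collection of homomorphisms which respect products, pushforward and pullback.
The next result shows that $\cl_\rho$ is not part of one.

\begin{thm}\label{thm.bivariant}
For every $\Lambda$, there is no Grothendieck transformation
\[
\gamma\colon A^p(X\to Y)\to H^{2p}(X\to Y,\Lambda)
\]
on projective schemes which is the usual cycle map when $Y$ is a point.
\end{thm}

\begin{proof}
We use the notation $Q,L,h,c,R$ of Example \ref{ex.rulings}. For $n=1,2$, let
$P_n\to Q$ be the $\PP^1$-bundle which compactifies the total space of
$L^{\otimes n}$. Its zero and infinity sections satisfy
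\begin{equation}\label{eq.sections}
[S_0]-[S_\infty]=nh\cap[P_n].
\end{equation}
Glue $P_1$ to $P_2$ along $S=S_0\sqcup S_\infty$, and call the result $X$. The
squaring map $P_1\to P_2$ and the identity of $P_2$ define a finite morphism
$X\to P_2$, so $X$ is projective.

Let $\beta_n\in A^{-1}(X\to Q)$ be the pushforward of the orientation class of
$P_n\to Q$, and put
\[
\alpha=(\beta_1-2\beta_2)\cdot c\in A^0(X\to Q).
\]
Define $\alpha^{\tp}\in H^0(X\to Q,\Lambda)$ by the same formula. If $\gamma$
exists, then
\[
\gamma(\alpha)\cdot[Q]=\gamma(\alpha\cdot[Q])=\alpha^{\tp}\cdot[Q].
\]
Since $Q$ is smooth, Poincar\'e duality gives $\gamma(\alpha)=\alpha^{\tp}$. We
will reach a contradiction by pulling back to $R$.

The pullback of $\alpha$ to $R_2$ vanishes because $c$ does. On $R_1$ we have
$c=h$. So the value of $\alpha$ on $[R_1]$ is the cycle
$h\cap([P_1]-2[P_2])$ over $R_1$, which is zero by \eqref{eq.sections}. As
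$R_1$ is smooth, the pullback of $\alpha$ to $R_1$ vanishes. By Proposition
\ref{prop.kimura}, $\alpha|_R=0$.

It remains to show that $\alpha^{\tp}|_R\ne0$. Restrict all the schemes to $R$.
The exact sequence of sheaves
$0\to\Lambda_X\to\Lambda_{P_1}\oplus\Lambda_{P_2}\to\Lambda_S\to0$ gives an
exact sequence
\[
H^0(S\to R,\Lambda)\to H^0(P_1\to R,\Lambda)\oplus H^0(P_2\to R,\Lambda)
\to H^0(X\to R,\Lambda).
\]
The first group is $\Lambda^2$, because $R$ is connected. The orientation
identifies $H^0(P_n\to R,\Lambda)$ with $H^2(P_n,\Lambda)$, and
$\alpha^{\tp}|_R$ is the image of $(c,-2c)$. If this image were zero, we would
have $c=a[S_0]+b[S_\infty]$ in $H^2(P_1,\Lambda)$ for some $a,b\in\Lambda$.
Restriction to a fiber gives $a+b=0$. Then \eqref{eq.sections} gives $c=ah$ in
$H^2(R,\Lambda)$, contrary to Example \ref{ex.rulings}.
\end{proof}

\section{Operational $K$-theory}

Anderson and Payne \cite{AnPa:15} defined a ring $\op K^0(X)$ of operators on
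Grothendieck groups of coherent sheaves. It receives a natural map from the
Grothendieck ring $K^0(X)$ of vector bundles, and this map is an isomorphism
when $X$ is smooth \cite[Corollary 4.5]{AnPa:15}. Pullback along an envelope is
injective \cite[Proposition 5.3]{AnPa:15}.

\begin{thm}\label{thm.K}
On complete schemes, the map $K^0(X)\to K^0_{\tp}(X)\otimes\QQ$ factors through
a natural ring homomorphism $\op K^0(X)\to K^0_{\tp}(X)\otimes\QQ$. The
corresponding statement for $K^0_{\tp}(X)$ is false.
\end{thm}

\begin{proof}
The Chern character identifies $K^0_{\tp}(X)\otimes\QQ$ with the even rational
cohomology of $X$. Apply Proposition \ref{prop.extend} to $F=\op K^0$, the
Chern character and the operator $\theta_\rho$. The Chern character of a vector
bundle lies in $V(X)$ by Theorem \ref{thm.main}(3). So the resulting
homomorphism takes the correct value on vector bundles, as one checks after
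pullback to the first term of a hypercovering.

For the second statement, take the line bundle $M$ on $D$ from Example
\ref{ex.moore}. It is trivial on each component, so $[M]=1$ in $\op K^0(D)$.
However, $[M]\neq1$ in $K^0_{\tp}(D)$, since its first Chern class is nonzero.
\end{proof}

\end{document}
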